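\documentclass[a4paper,11pt]{article}

\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\loc}{loc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{mydef}[lemma]{Definition}

\title{\sffamily\bfseries On Greenberg's generalized conjecture at the prime $2$}
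\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Greenberg \cite{Greenberg} conjectured that the unramified Iwasawa module of the compositum of all $\Z_p$-extensions of a number field is pseudo-null. Minardi \cite{Minardi} proved this for imaginary quadratic fields of class number prime to $p$, which for $p=2$ form a set of density zero. By bounding the tangent cone of the support of the Iwasawa module in terms of Legendre symbols, we prove that the conjecture holds at $p=2$ for $100\%$ of imaginary quadratic fields.
\end{abstract}

\tableofcontents

\section{Introduction}
A central expectation of Iwasawa theory is that class groups become small in the limit over all $\Z_p$-extensions of a number field. Let $K$ be a number field, let $\widetilde{K}$ be the compositum of its $\Z_p$-extensions, and let $L$ be the maximal unramified abelian pro-$p$ extension of $\widetilde{K}$. Then
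\[
X=\Gal(L/\widetilde{K})
\]
is a finitely generated torsion module over $\Lambda=\Z_p[[\Gal(\widetilde{K}/K)]]$, see \cite{Greenberg73}. Greenberg's generalized conjecture \cite[Conjecture~3.5]{Greenberg} asserts that $X$ is \emph{pseudo-null}, which means that its support contains no prime of height one. The first fields for which $\Lambda$ has more than one variable are the imaginary quadratic fields, and the conjecture is open already for them.

The basic result in this case is due to Minardi \cite[Proposition~3.A]{Minardi}, who proved the conjecture when $p$ does not divide the class number. It was extended to certain fields of higher degree by Itoh \cite{Itoh}, Fujii \cite{Fujii} and Takahashi \cite{Takahashi}. Further sufficient conditions, for the conjecture or for a weak form of it, can be found in \cite{AB, Murakami, NQD, Yanagisawa}. For $p=3$, Minardi's theorem applies to at least half of all imaginary quadratic fields by the work of Davenport and Heilbronn \cite{DH}. For $p=2$, genus theory shows that it applies only when a single prime ramifies in $K$. To the best of our knowledge, the conjecture was not known for a positive proportion of imaginary quadratic fields at $p=2$, nor for a set of density one at any prime.

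\begin{theorem}\label{Thm1}
The number of squarefree integers $0<d\leq N$ for which Greenberg's generalized conjecture fails for $\Q(\sqrt{-d})$ and $p=2$ is $o(N)$.
\end{theorem}

No condition is imposed on the decomposition of $2$. Ozaki \cite[Theorem~2]{Ozaki}, see also \cite[Theorem~1.2]{Kataoka}, showed that the conclusion of the following corollary holds for every imaginary quadratic field that satisfies the conjecture.

\begin{cor}
For $100\%$ of imaginary quadratic fields $K$ the following holds. With finitely many exceptions, every $\Z_2$-extension of $K$ in which some prime above $2$ does not split has $\mu=0$, and has $\lambda=1$ or $\lambda=0$ according as $2$ splits in $K$ or not.
\end{cor}

In contrast, the $\lambda$-invariant of the cyclotomic $\Z_2$-extension grows with the number of ramified primes \cite{Ferrero}.

Our proof starts from a criterion that involves nothing deeper than Legendre symbols. From now on we work at the prime $2$, and $p,q$ denote odd primes. Hilbert symbols $(-,-)_v$ take values in $\FF_2$, and $[a]$ is the class of $a$ in the $\FF_2$-vector space $\Q^*/\Q^{*2}$. A \emph{splitting} of a squarefree integer $d>0$ is a pair of squarefree integers $d_1<0$ and $d_2>1$ such that
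\[
d_1d_2\in\{-d,-4d\}\quad\text{and}\quad (d_1,d_2)_v=0\text{ for all places }v.
\]
It partitions the set $P$ of odd prime divisors of $d$ into the sets $P_i$ of odd prime divisors of $d_i$. Put $H=H_1\oplus H_2$, where
\[
H_1=\langle[-1],[2],[p]:p\in P_1\rangle,\qquad H_2=\langle[2],[p]:p\in P_2\rangle.
\]
Let $F$ be a field of characteristic $2$, and extend the Hilbert symbols $F$-linearly. For $\xi=(t,w,z)\in F^3$ and $x=(x_1,x_2)\in H\otimes F$ we define
\begin{equation}\label{eE}
E_{i,v}(x)=t\,(2,x_i)_v+w\,(-d_i,x_i)_v+z\,(d_i,x_{3-i})_v,
\end{equation}
and we write $E_p=E_{i,p}$ for $p\in P_i$. We call $x$ a \emph{solution} at $\xi$ if $E_p(x)=0$ for all $p\in P$. Let $V=\Q_2^*/\Q_2^{*2}$ and let $\loc:H\otimes F\to V^2\otimes F$ be the natural map. A solution is \emph{strict} if $\loc(x)=0$.

\begin{theorem}\label{Thm2}
Let $d>0$ be squarefree with a prime divisor congruent to $\pm3$ modulo $8$. Suppose that, for every splitting of $d$, only finitely many points $(t:w:z)\in\PP^2(\overline{\FF}_2)$ admit a non-zero strict solution. Then Greenberg's generalized conjecture holds for $\Q(\sqrt{-d})$ at the prime $2$.
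\end{theorem}

The reason is that a divisor in the support of $X$ has a tangent cone at the closed point, which defines a plane curve over $\FF_2$, and \eqref{eE} is the linearization of the equations of this support. This is an arithmetic version of the tangent cone inclusion for cohomology jump loci \cite{Libgober}. The use of residue symbols as linking numbers that approximate Iwasawa modules is familiar from arithmetic topology, see \cite{Mizusawa, Morishita}.

There are two difficulties in passing to Theorem~\ref{Thm1}. The first is that the criterion can fail for a local reason. For instance, if $d_2$ is a square in $\Q_2$, then $(0,[d_2])$ is a strict solution along the whole line $t=0$. In Section~\ref{sAlg} we therefore derive finer constraints at $2$ along three special lines. The second is that we must exclude curves of unbounded degree, for a matrix that is constrained by quadratic reciprocity and whose shape depends on the splitting. We do this in Sections~\ref{sComb} and~\ref{sProof} by revealing one prime at a time, in the manner of Costello, Tao and Vu \cite{CTV}.

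Section~\ref{sEqui} transfers statements about random matrices to integers. Equidistribution theorems for matrices of Legendre symbols were proved by Smith \cite[Section~6]{Smith} and by Chan, Koymans, Milovic and Pagano \cite[Section~5]{CKMP}. We prove a simpler variant in which the small primes may behave arbitrarily. The union bound by which we discard unbalanced splittings is the one used for kernel vectors in \cite{Smith} and \cite[Section~6]{CKMP}.

\section{Algebraic results}\label{sAlg}
We first record some identities for the system \eqref{eE}. We then show that a counterexample to the conjecture produces many solutions.

\subsection{Splittings}
Fix a splitting of $d$. Put $\epsilon(p)=(-1,p)_p$ and $\delta(p)=(2,p)_p$. A \emph{block} is one of the eight sets $\{p\in P_i:p\equiv a\bmod 8\}$ with $a$ odd. We write $a\sim b$ if $a$ and $b$ have the same class in $V$.

\begin{lemma}\label{lRec}
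Every solution $x$ satisfies $E_{1,2}(x)=E_{2,2}(x)=0$.
\end{lemma}

\begin{proof}
By Hilbert reciprocity it suffices to show that $E_{i,v}(x)=0$ for $v\neq2$. This is clear for odd primes outside $P$, and it is assumed on $P_i$. At a prime of $P_{3-i}$ the classes $2$, $-d_i$, $x_i$ are unramified and $d_i$ is a square. At infinity, every symbol has one of the positive entries $2,-d_1,d_2,x_2$.
\end{proof}

Let $Z=\langle[-1],[2],[d_1]\rangle\oplus\langle[2],[d_2]\rangle\subseteq H$. For
\[
\zeta=(\alpha[-1]+\beta_1[2]+\kappa_1[d_1],\ \beta_2[2]+\kappa_2[d_2])\in Z\otimes F,
\]
the relations $(-d_i,d_i)_p=(d_1,d_2)_p=0$ give
\begin{equation}\label{eZ}
E_p(\zeta)=
\begin{cases}
w\alpha\,\epsilon(p)+(t\kappa_1+w\beta_1+z\beta_2)\,\delta(p)&\text{if }p\in P_1,\\
z\alpha\,\epsilon(p)+(t\kappa_2+w\beta_2+z\beta_1)\,\delta(p)&\text{if }p\in P_2.
\end{cases}
\end{equation}
In particular $E_p(\zeta)$ is constant on blocks. Let $\theta\in\{\epsilon,\delta,\epsilon+\delta\}$ be the character modulo $8$ that vanishes on the odd part of $d_2$, where we take $\theta=\epsilon$ if this odd part is $1$ modulo $8$. It extends to a linear form on $V$ that kills $2$ and $d_2$. We regard $\theta$ as a function on $P_2$, and we set $\theta(p)=0$ for $p\in P_1$.

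\begin{lemma}\label{lZ}
Suppose that no block is empty and that $(w,z)\neq(0,0)$.
\begin{enumerate}
\item If $w\neq z$, the solutions in $Z\otimes F$ form a space of dimension $2$.
\item Assume that $t(t+w)(t+w+z)\neq0$. Let $\zeta\in Z\otimes F$ and $e\in F$ satisfy $\loc(\zeta)=0$ and $E_p(\zeta)=e\,\theta(p)$ for all $p\in P$. If $w\neq0$ or $e=0$, then $\zeta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\epsilon$ and $\delta$ are linearly independent on each $P_i$, so \eqref{eZ} forces $\alpha=0$ in both parts. In (i) there remain two independent equations in four unknowns.

In (ii) we have $t\kappa_1+w\beta_1+z\beta_2=0$. The condition $\loc(\zeta)=0$ gives $\beta_i=a_i\kappa_i$ with $a_i\in\{0,1\}$, and also $\kappa_i=0$ unless $d_i\sim1$ or $d_i\sim2$. If $\theta=\delta$, the odd part of $d_2$ is $7$ modulo $8$. Then $\kappa_2=0$ and $(t+wa_1)\kappa_1=0$, so $\zeta=0$. If $\theta\neq\delta$, then \eqref{eZ} also gives $t\kappa_2+w\beta_2+z\beta_1=0$. The two equations in $\kappa_1,\kappa_2$ have determinant $t^2$, $t(t+w)$ or $(t+w+z)^2$, so again $\zeta=0$.
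\end{proof}

\subsection{A dihedral representation}
For the rest of this section, $d$ has a prime divisor congruent to $\pm3$ modulo $8$, and we assume that the conjecture fails for $K=\Q(\sqrt{-d})$. We identify $[a]$ with the quadratic character $\chi_a:G_\Q\to\FF_2$.

Let $K^-$ be the anticyclotomic $\Z_2$-extension of $K$, so that $D=\Gal(K^-/\Q)\cong\Z_2\rtimes\{\pm1\}$. We call the elements of $\Gal(K^-/K)$ rotations and the other elements of $D$ reflections. Let $\sigma_1$ be a complex conjugation, let $R$ be a topological generator of the rotations, and put $\sigma_2=\sigma_1R$. Every reflection is conjugate to exactly one $\sigma_i$, and we then say that it has \emph{type} $i$. Define squarefree integers $d_1,d_2$ by requiring that $\chi_{d_1},\chi_{d_2}$ be the basis of $\Hom(D,\FF_2)$ dual to $\sigma_1,\sigma_2$.

The pair $(d_1,d_2)$ is a splitting of $d$. Indeed $d_1<0$, $d_2>1$ and $[d_1d_2]=[-d]$, and $K^-/K$ is unramified outside $2$. The inertia group in $D$ of a prime $p\in P$ is generated by a reflection, say of type $i$, so $p$ divides $d_i$ and not $d_{3-i}$. A reflection generates its own centralizer, so the decomposition group equals the inertia group. Hence $d_{3-i}$ is a square modulo $p$. The symbol $(d_1,d_2)_2$ then vanishes by reciprocity.

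Our assumption on $d$ now shows that $d_2\neq2$, so $\sqrt2\notin K^-$. Therefore
\[
G:=\Gal(\widetilde{K}/\Q)=\gamma^{\Z_2}\times D,
\]
where $D$ fixes the cyclotomic $\Z_2$-extension of $\Q$ and $\gamma$ fixes $K^-$. We have $\Lambda=\Z_2[[S,T]]$ with $R=1+S$ and $\gamma=1+T$.

\begin{lemma}\label{lPrime}
The support of $X$ contains a prime $\mathfrak{p}$ of height one with $T\notin\mathfrak{p}$ and $\mathfrak{p}\cap\Z_2[[S]]=0$.
\end{lemma}

\begin{proof}
By assumption the support contains a prime $\mathfrak{p}$ of height one. Let $K_\infty$ be the cyclotomic or the anticyclotomic $\Z_2$-extension of $K$. Then $X/SX$, respectively $X/TX$, embeds in $\Gal(L/K_\infty)^{\mathrm{ab}}$. There are finitely many primes of $K_\infty$ above $2$, and their inertia groups in this group are procyclic. The quotient by these inertia groups is the unramified Iwasawa module of $K_\infty$. That module is torsion by Iwasawa's theorem \cite[Section~13.3]{Washington}, and in the cyclotomic case it is finitely generated over $\Z_2$ by the theorem of Ferrero and Washington \cite{FW}.

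Hence $X/TX$ is torsion over $\Z_2[[S]]$ and $X/(2,S)X$ is finite. So neither $(T)$ nor $(2,S)$ is in the support of $X$, which gives $\mathfrak{p}\neq(T)$ and $\mathfrak{p}\not\subseteq(2,S)$. By Weierstrass preparation $\Lambda/\mathfrak{p}$ is finite over $\Z_2[[S]]$. Since it has dimension $2$, it contains $\Z_2[[S]]$.
\end{proof}

Let $B$ be the domain obtained from $\Lambda/\mathfrak{p}$ by adjoining a square root $u$ of $1+S$, and let $\Omega$ be its field of fractions. Then $B$ is a complete Noetherian local ring of dimension $2$, with maximal ideal $\mathfrak{m}$ and residue field $\FF_2$. Put $s=u+u^{-1}\in\mathfrak{m}$. The matrices
\[
\rho(\sigma_1)=\begin{pmatrix}-1&s\\0&1\end{pmatrix},\qquad
\rho(\sigma_2)=\begin{pmatrix}1&0\\s&-1\end{pmatrix},\qquad
\rho(\gamma)=1+T
\]
lie in the pro-$2$ group $1+M_2(\mathfrak{m})$, and the first two are involutions. They therefore define a continuous representation $\rho:G\to\GL_2(B)$. The vectors $f=(u,1)$ and $\rho(\sigma_1)f=(u^{-1},1)$ are eigenvectors of $\rho(R)$ with eigenvalues $1+S$ and $(1+S)^{-1}$. By Lemma~\ref{lPrime} they are independent, and $\rho(R^k)-1$ is invertible over $\Omega$ for all integers $k\geq1$.

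Put $\GG=\Gal(L/\Q)$. Let $\GG_2\subseteq\GG$ be a decomposition group at $2$, and let $\Delta$ be its image in $G$.

\begin{prop}\label{pCocycle}
The subgroup $\Delta$ is open in $G$. There is a continuous cocycle $c_0:\GG\to B^2$ for $\rho$ that is non-zero on $X$ and whose restriction to $\GG_2$ is the coboundary of a vector in $\Omega^2$.
\end{prop}

\begin{proof}
If $2$ does not split in $K$, then $\Delta$ is open because the class number is finite. Suppose that $2=\mathfrak{q}\overline{\mathfrak{q}}$. The decomposition field of $\mathfrak{q}$ in $\widetilde{K}/K$ is unramified outside $\overline{\mathfrak{q}}$ and split at $\mathfrak{q}$. It is finite over $K$ by class field theory, since a generator of a power of $\mathfrak{q}$ topologically generates an open subgroup of the units $\Z_2^*$ at $\overline{\mathfrak{q}}$. Thus $\Delta$ is open, and it contains $h=R^k$ for some $k\geq1$.

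As $\mathfrak{p}$ is in the support of $X$, there is a non-zero $\Lambda$-linear map $\psi_0:X\to B$. The map
\[
\psi(a)=\psi_0(a)f+\psi_0(\sigma_1a)\rho(\sigma_1)f
\]
is a non-zero $G$-equivariant homomorphism $X\to B^2$. Lift $\gamma$ to $\tilde\gamma\in\GG$. Since $\gamma$ is central in $G$, the formula $c_0(g)=\psi(\tilde\gamma g\tilde\gamma^{-1}g^{-1})$ defines a cocycle. Its restriction to $X$ is $T\psi\neq0$.

The group $X\cap\GG_2$ injects into the quotient of $\GG_2$ by inertia, which is abelian, so it is central in $\GG_2$. Its image under $c_0$ is then fixed by $\rho(h)$ and hence zero. So $c_0|_{\GG_2}$ is inflated from $\Delta$. Subtract the coboundary that has the same value at $h$. The resulting cocycle on $\Delta$ vanishes on the closed normal subgroup generated by $h$. Its values are therefore fixed by $\rho(h)$, and it is zero.
\end{proof}

\subsection{The tangent cone}
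The ideal $\mathfrak{a}=(T,2,s)$ of $B$ is $\mathfrak{m}$-primary, because $S=us-2$. Hence the graded ring $\bigoplus_n\mathfrak{a}^n/\mathfrak{m}\mathfrak{a}^n$ has dimension $2$. In other words, the closed fibre of the blow-up of $\mathfrak{a}$ is a one-dimensional closed subscheme of $\PP^2_{\FF_2}$. Let $C$ be an irreducible curve over $\FF_2$ in this fibre. Choose a discrete valuation ring $\OO$ of $\Omega$ that dominates the local ring of the blow-up at the generic point of $C$, and let $F$ be its residue field. Let $\pi$ generate $\mathfrak{a}\OO$. Then the reduction
\[
\xi=(t,w,z)\in F^3\quad\text{of}\quad(T/\pi,\ 2/\pi,\ s/\pi)
\]
represents the generic point of $C$.

The cocycle $c_0$ and the coboundaries span a three-dimensional $\Omega$-vector space. Its elements have bounded denominators, so those with values in $\OO^2$ form a lattice $\mathcal{C}$ of rank $3$. Since $\rho\equiv1\bmod\pi$, each $c\in\mathcal{C}$ reduces to a homomorphism $x=(x_1,x_2):\GG\to F^2$, which is continuous because $\OO$ dominates $B$. These reductions form an $F$-vector space $\WW$ of dimension $3$.

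\begin{lemma}\label{lComm}
Let $c\in\mathcal{C}$ have reduction $x$. Let $\tau\in\GG$ map to a reflection of type $i$ in $D\subseteq G$, and suppose that $c(\tau^2)=0$. Then $x_{3-i}(\tau)=0$. If moreover $\phi\in\GG$ maps to $\gamma^n$ with $n\in\Z_2$, and $c(\phi\tau)=c(\tau\phi)$, then
\[
tn\,x_i(\tau)+w\,x_i(\phi)+z\,x_{3-i}(\phi)=0.
\]
\end{lemma}

\begin{proof}
By symmetry take $i=1$. Write $\rho(\tau)=g\rho(\sigma_1)g^{-1}$ with $g\equiv1\bmod\pi$. From $(1+\rho(\tau))c(\tau)=0$ we get $c(\tau)=\lambda\,g\binom{1}{0}$ with $\lambda\in\OO$, which proves the first claim. The identity $(\rho(\phi)-1)c(\tau)=(\rho(\tau)-1)c(\phi)$ becomes
\[
((1+T)^n-1)\lambda=\begin{pmatrix}-2&s\end{pmatrix}g^{-1}c(\phi).
\]
Divide by $\pi$ and reduce.
\end{proof}

\begin{theorem}\label{tCone}
The space $\WW$ consists of solutions at $\xi$, and $\dim\loc(\WW)\leq2$. In particular, there is a non-zero strict solution at the generic point of $C$.
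\end{theorem}

\begin{proof}
Let $x\in\WW$. It is unramified at the odd primes outside $P$. Since $L/\widetilde{K}$ is unramified, an inertia group in $\GG$ at $p\in P_i$ is generated by an involution $\tau$ that maps to a reflection of type $i$. Complex conjugation is an involution of type $1$. By Lemma~\ref{lComm}, $x_{3-i}$ is unramified on $P_i$ and $x_2$ is trivial on complex conjugation. Hence $x\in H\otimes F$.

Let $p\in P_i$. The decomposition and inertia groups at $p$ have the same image in $D$, so there is a Frobenius lift $\phi$ with trivial image in $D$. It commutes with $\tau$. Under local reciprocity it corresponds to the unique class in $\Q_p^*/\Q_p^{*2}$ of odd valuation that is orthogonal to $d_i$, and this is the class of $-d_i$. Thus $\chi_a(\phi)=(-d_i,a)_p$ for all $a$. If $\phi$ maps to $\gamma^n$, then $n\equiv\chi_2(\phi)=\delta(p)\bmod2$. We obtain
\[
n\,x_i(\tau)=(2,x_i)_p,\qquad x_i(\phi)=(-d_i,x_i)_p,\qquad x_{3-i}(\phi)=(d_i,x_{3-i})_p,
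\]
and Lemma~\ref{lComm} gives $E_p(x)=0$.

By Proposition~\ref{pCocycle}, the restrictions to $\GG_2$ of the elements of $\mathcal{C}$ are coboundaries over $\Omega$. They form a free $\OO$-module of rank at most $2$, whose reduction is $\loc(\WW)$.
\end{proof}

\subsection{The exceptional lines}
We call $t=0$, $t=w$ and $t=w+z$ the \emph{exceptional lines}. At their generic points we normalize $w=1$, and then $z$ is transcendental over $\FF_2$.

\begin{mydef}
A \emph{test cone} is a set of equations on $V^2\otimes\FF_2(z)$, with coefficients in $\FF_2[z]$ of degree at most $2$, of one of two kinds. It consists either of linear equations defining a subspace of dimension at most $3$, or of linear equations defining a subspace of dimension $4$ together with one quadratic form that is non-zero on this subspace.
\end{mydef}

There are only finitely many test cones, and they do not depend on $d$.

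\begin{theorem}\label{tLocal}
If $C$ is an exceptional line, then $\loc(\WW)$ satisfies the equations of some test cone.
\end{theorem}

\begin{proof}
We take $\pi=2$. For $v\in\OO^2$ with reduction $(v_1,v_2)$, the coboundary of $v/2$ reduces to the element of $\WW$ with components
\[
x_i=tv_i[2]+(v_i+zv_{3-i})[d_i].
\]
If $\loc$ maps these elements onto a plane, then this plane is $\loc(\WW)$ by Theorem~\ref{tCone}, and it is defined by a test cone. So suppose that $\loc(x)=0$ for some $(v_1,v_2)\neq0$. If $t=0$, then some $d_i\sim1$, because $z\neq1$. If $t\neq0$ and $v_i\neq0$, then $d_i\sim2$. In that case $d_{3-i}\sim1$ or $d_{3-i}\sim2$, since otherwise $v_{3-i}=zv_i=0$. This leaves the three cases below, up to exchanging the indices $1$ and $2$, which does not affect the arguments.

Recall that every $c\in\mathcal{C}$ restricts on $\GG_2$ to a cocycle of $\Delta$. Since $2$ is totally ramified in the cyclotomic $\Z_2$-extension of $\Q$, the group $\Delta$ surjects onto $\gamma^{\Z_2}$, with kernel $\Delta_0=\Delta\cap D$. If $\Delta$ has two topological generators, then $\Hom(\Delta,\FF_2)$ lies in a plane $\Pi\subseteq V$, and $\loc(\WW)\subseteq\Pi^2\otimes F$.

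\emph{Case 1: $d_1\sim2$, and $d_2\sim1$ or $d_2\sim2$.} Both $\chi_{d_i}$ vanish on $\Delta_0$, so $\Delta_0$ consists of rotations and $\Delta$ has two generators. By Lemma~\ref{lRec}, the form
\[
E_{1,2}(x)=(t+1)(2,x_1)_2+(-1,x_1)_2+z\,(2,x_2)_2
\]
vanishes on $\loc(\WW)$. It does not vanish on $\Pi^2\otimes F$, because a plane in the three-dimensional space $V$ cannot be orthogonal to both $2$ and $-1$. This gives a linear test cone.

\emph{Case 2: $d_2\sim1$, $d_1\not\sim1$ and $d_1\not\sim2$.} The character $\chi_{d_1}+\chi_{d_2}$ is non-trivial on $\Delta_0$. So $\Delta_0$ contains a reflection $\tau$, and it is generated by its reflections, all of which have type $1$. By Lemma~\ref{lComm}, $x_2$ vanishes on $\Delta_0$. This says that $x_2\in F\cdot[2]$ in $V\otimes F$.

If $\gamma\in\Delta$, Lemma~\ref{lComm} also gives the relation $t\,x_1(\tau)+x_1(\gamma)+z\,x_2(\gamma)=0$. It involves $x_1$ non-trivially, since $\chi_2(\tau)=0$ and $\chi_2(\gamma)=1$. If $\gamma\notin\Delta$, choose $g=\gamma R^j\in\Delta$ with $j\in\Z_2$. Then $R^j\notin\Delta_0$, while $R^{2j}=g\tau g^{-1}\tau\in\Delta_0$. So $R^{2j}$ generates the rotations in $\Delta_0$, the elements $g$ and $\tau$ generate $\Delta$, and $x_1\in\Pi\otimes F$. Either way we obtain a linear test cone.

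\emph{Case 3: $d_1\sim d_2\sim1$.} Now $\Delta$ is abelian, and $\Delta_0$ is generated by $h=R^k$ with $k\geq2$ a power of $2$. After passing to an odd power and multiplying by a power of $h$, we find a second generator $g=\gamma^nR^j$ of $\Delta$, where $j$ is either $0$ or a power of $2$ less than $k$. Put $\tilde z=s/2\in\OO$ and
\[
J=\begin{pmatrix}\tilde z&-1\\1&-\tilde z\end{pmatrix},\quad\text{so that}\quad J^2=\tilde z^2-1,\qquad\rho(R)=(2\tilde z^2-1)+2\tilde zJ.
\]
Writing $\rho(R^l)=a_l+b_lJ$, we have
\[
a_l^2-(\tilde z^2-1)b_l^2=1,\qquad a_{2l}=2a_l^2-1,\qquad b_{2l}=2a_lb_l.
\]
It follows that $a_k\equiv1$ and $b_k\equiv0$ modulo $4$, and then that $a_k-1=(\tilde z^2-1)b_k^2/(a_k+1)$ lies in $2b_k\OO$. So $\rho(h)-1=b_k(J+\eta)$ with $\eta\in2\OO$ and $b_k\neq0$. Also $\rho(g)-1=a+bJ$ with $a\in\OO$ and $b=(1+T)^nb_j$.

As $g$ and $h$ commute, every $c\in\mathcal{C}$ satisfies $(a+bJ)c(h)=b_k(J+\eta)c(g)$. Taking the determinant against $c(h)$ eliminates $a$ and gives
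\[
b\det(c(h),Jc(h))=b_k\det(c(h),(J+\eta)c(g)).
\]
If $j=0$, then $b=0$, and so $\det(x(h),Jx(g))=0$ for all $x\in\WW$. If $j\neq0$, then $b_k\in2b\OO$, and so $\det(x(h),Jx(h))=0$ for all $x\in\WW$. The reduction of $J$ is not scalar, so both are non-zero quadratic forms in the four coordinates $x(g),x(h)$ of $\Pi^2\otimes F$. This gives a test cone of the second kind.
\end{proof}

We now specialize to a finite field. Let $m$ exceed a suitable absolute constant, put $F_0=\FF_{2^m}$, and fix $z_0$ with $F_0=\FF_2(z_0)$. An irreducible plane curve is \emph{ordinary} if it is neither an exceptional line nor one of the lines $w=0$ and $z=0$.

\begin{prop}\label{pABC}
There is a list of $O(1)$ pairs $(Y,e)$, independent of $d$, with $e\in\{3,4\}$, $Y\subseteq V^2\otimes F_0$ and $|Y|\leq2|F_0|^e$, such that the splitting $(d_1,d_2)$ has one of the following properties.
\begin{itemize}
\item[\textup{(A)}] There is a non-zero strict solution at the generic point of an ordinary curve.
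\item[\textup{(B)}] There is a non-zero strict solution at $(z_0,0,1)$ or at $(z_0,1,0)$.
\item[\textup{(C)}] For some $t_0\in\{0,1,1+z_0\}$ and some pair $(Y,e)$ in the list, at least $|F_0|^e$ solutions $x\in H\otimes F_0$ at $(t_0,1,z_0)$ have $\loc(x)\in Y$.
\end{itemize}
The implied constant is absolute.
\end{prop}

\begin{proof}
The dimension of the kernel of a matrix does not drop under specialization. So Theorem~\ref{tCone} gives (A) or (B) unless $C$ is exceptional.

For large $m$, substituting $z=z_0$ in a test cone preserves the rank of its linear equations and the non-vanishing of its quadratic form. We put in the list the zero set of each specialized test cone, with $e=3$, and the zero set of its linear equations alone, with $e=4$.

Let $C$ be exceptional and take the test cone of Theorem~\ref{tLocal}. Let $\WW'$ be the space of solutions $x$ over $\FF_2(z)$ such that $\loc(x)$ satisfies its linear equations. Then $\WW\subseteq\WW'\otimes F$. If $\dim\WW'\geq4$, specialization gives (C) with $e=4$. Otherwise $\WW=\WW'\otimes F$, so $\loc(\WW')$ satisfies all equations of the test cone. The module $\WW'\cap(H\otimes\FF_2[z])$ is a direct summand of rank $3$, and its specialization gives (C) with $e=3$.
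\end{proof}

\section{Two combinatorial results}\label{sComb}
Let $r$ be a parameter tending to infinity. We consider an ordered set $I$ of $k$ indices, where $r/4\leq k\leq r$. Each $p\in I$ has a \emph{side} $i(p)\in\{1,2\}$ and values $\epsilon(p),\delta(p)\in\FF_2$, which divide $I$ into eight blocks. We assume that $I$ is \emph{balanced}, meaning that each block has $k/8+O(r^{2/3})$ elements. At most $r^{1/5}$ indices are declared \emph{small}, and the others are \emph{large}.

Let $A$ be a random $I\times I$ matrix over $\FF_2$ with
\[
A(p,q)+A(q,p)=\epsilon(p)\epsilon(q)\quad\text{for }p\neq q.
\]
The entries with two small indices are fixed arbitrarily. The remaining entries on and above the diagonal are independent and uniform. For $\xi=(t,w,z)$ we define the matrix $M=M(\xi)$ by
\[
M(p,q)=t\,\delta(p)\mathbf{1}_{p=q}+
\begin{cases}
wA(p,q)&\text{if }i(p)=i(q),\\
zA(p,q)&\text{if }i(p)\neq i(q).
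\end{cases}
\]
The \emph{block sums} of a vector are the sums of its coordinates over each block. Our estimates are uniform in all the fixed data. The first result treats one point over a finite field.

\begin{lemma}\label{lMoment}
Fix $F_0=\FF_{2^m}$ with $m\geq2$, and fix $\xi\in F_0^3$ whose coordinate ratios generate $F_0$. Let $\mathbf{e}\in F_0^I$ and $\mathbf{s}\in F_0^8$. The expected number of non-zero $\lambda\in F_0^I$ with block sums $\mathbf{s}$ and $M\lambda=\mathbf{e}$ is at most
\[
|F_0|^{-8}+o(1)\quad\text{if }wz\neq0,\qquad\qquad|F_0|^{-7}+o(1)\quad\text{if }w=0.
\]
If $z=0$, then $M$ is a direct sum of two matrices, one for each side. For either of them, the expected number of non-zero vectors with prescribed image and four prescribed block sums is at most $|F_0|^{-4}+o(1)$.
\end{lemma}

\begin{proof}
At most one coordinate of $\xi$ is zero. Suppose first that $z\neq0$. The number in question is
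\begin{equation}\label{eFourier}
|F_0|^{-k}\sum_{\lambda}\sum_{\mu\in F_0^I}(-1)^{\Tr(\mu\cdot(M\lambda+\mathbf{e}))},
\end{equation}
where $\lambda$ runs over the non-zero vectors with block sums $\mathbf{s}$. Put $u_p=(\lambda_p,\mu_p)\in F_0^2$, and equip $F_0^2$ with the non-degenerate alternating $\FF_2$-bilinear form
\[
\omega((a,b),(a',b'))=\Tr(ab'+a'b).
\]
In the exponent, a random entry $A(p,q)$ above the diagonal has coefficient $\omega(wu_p,u_q)$ or $\omega(zu_p,u_q)$, according as the sides agree or not. A random entry $A(p,p)$ has coefficient $\Tr(w\lambda_p\mu_p)$. A term has expectation zero unless all these coefficients vanish, and we keep only the terms for which they do.

Let $U_i\subseteq F_0^2$ be the $\FF_2$-span of the $u_p$ with $p$ large on side $i$. Whether a term is kept depends only on $U_1$, $U_2$ and the $u_p$ with $p$ small. For the terms that are kept, the quadratic form $(a,b)\mapsto\Tr(wab)$ vanishes on $U_i$, and
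\begin{equation}\label{ePerp}
wU_i+zU_{3-i}\subseteq U_i^\perp.
\end{equation}
In particular $\dim U_1+\dim U_2\leq2m$. There are $O_m(1)$ pairs $(U_1,U_2)$, and each accounts for at most
\[
2^{(\dim U_1+\dim U_2)k/2+O_m(r^{2/3})}
\]
terms. So the pairs with $\dim U_1+\dim U_2<2m$ contribute $o(1)$.

Now fix a pair with $\dim U_1+\dim U_2=2m$, and suppose that $tU_i\not\subseteq U_i^\perp$ for some $i$. Then $\lambda\neq0$ holds automatically. The signs of our terms do not depend on the random entries on and above the diagonal, so we may compute them with these entries set to zero. Fix the $u_p$ with $p$ small. At a cost of $o(1)$ we let each of the other $u_p$ run freely over $U_{i(p)}$, and we detect the block sums by additive characters. Let $p$ be a large index on side $i$ with $\epsilon(p)=0$ and $\delta(p)=1$. Its row and column in $A$ are now zero. So the sum over $u_p$ factors out, and its exponent is $\Tr(t\lambda_p\mu_p)$ plus a linear form. The polar form $\omega(t\,\cdot,\cdot)$ is non-zero on $U_i$, so this Gauss sum has absolute value at most $|U_i|/2$. There are $k/8+O(r^{2/3})$ such indices, and the pair contributes $o(1)$.

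For the remaining pairs we have $tU_i\subseteq U_i^\perp$ for both $i$. Choose a non-zero $a\in\{t,w\}$. Then $aU_i\subseteq U_i^\perp$, so both $U_i$ have dimension $m$ and $U_i^\perp=aU_i$. By \eqref{ePerp}, each $U_i$ is stable under $t/a$, $w/a$ and $(z/a)^2$. These generate $F_0$, so $U_i$ is an $F_0$-line and $U_i^\perp=U_i$. Since $z\neq0$, the two lines are equal, and the $u_p$ with $p$ small lie on this line as well. As $\lambda\neq0$, we get $\mu=b\lambda$ for some $b\in F_0$. Each $b$ contributes at most $|F_0|^{-k}|F_0|^{k-8}$ to \eqref{eFourier}. If $w\neq0$, the vanishing of the quadratic form on the line forces $b=0$. This proves the first two bounds.

If $z=0$, then $w\neq0$, and we run the same argument on one side. There is a single space $U$, and $wU\subseteq U^\perp$ gives $\dim U\leq m$. Up to $o(1)$, only the spaces with $\dim U=m$ and $tU\subseteq U^\perp=wU$ contribute. They are $F_0$-lines, so again $\mu=0$, and we obtain $|F_0|^{-4}+o(1)$.
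\end{proof}

The second result treats all transcendental points at once.

\begin{lemma}\label{lSpread}
With probability $1-O(2^{-r/20})$ the following holds. Let $F$ be any field of characteristic $2$, and let $\xi=(t,1,z)\in F^3$ with $t$ or $z$ transcendental over $\FF_2$. Let $\lambda\in F^I$ be non-zero, and suppose that $M\lambda$ or $M^{\mathsf{T}}\lambda$ is constant on blocks. Then the coordinates of $\lambda$ span an $\FF_2$-space of dimension greater than $r^{1/4}$.
\end{lemma}

\begin{proof}
The transpose of $A$ is a random matrix of the same kind, so it suffices to treat $M$. Take a counterexample, with $M\lambda=\mathbf{e}$. Let $U_i\subseteq F$ be the $\FF_2$-span of the coordinates of $\lambda$ on side $i$, and put
\[
W_i=U_i+zU_{3-i},\qquad W_i'=W_i+tU_i.
\]
Then $W_i'\neq U_i$ for some $i$. Otherwise the non-zero finite set $U_1+U_2$ would be stable under $t$ and $z$, and both would be algebraic.

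The equations $M\lambda=\mathbf{e}$ can be written in terms of the following data: the abstract $\FF_2$-spaces $U_i$ and $W_i'$, the linear maps between them given by $1$, $t$ and $z$, and the eight values of $\mathbf{e}$, each of which lies in the corresponding $W_i'$. All dimensions are $O(r^{1/4})$, so there are $2^{O(\sqrt r)}$ such data up to isomorphism. Fix one of them.

A solution $\lambda$ satisfies $t\delta(p)\lambda_p+\mathbf{e}_p\in W_i$ for $p$ on side $i$. This leaves at most $|U_i|$ values of $\lambda_p$ if $\delta(p)=0$, and at most $|U_i||W_i|/|W_i'|$ values if $\delta(p)=1$. Fix such a vector $\lambda$ whose coordinates span $U_1$ and $U_2$, and choose a set $I'$ of at most $2r^{1/4}$ indices whose coordinates already span them. Condition on all entries of $A$ except those that link $I'$ to the large indices outside $I'$. For large $p\notin I'$, the coordinates $(M\lambda)_p$ are then independent and uniform on cosets of $W_{i(p)}$. So the probability that $M\lambda=\mathbf{e}$ is at most $2^{O(\sqrt r)}\prod_{p\in I}|W_{i(p)}|^{-1}$.

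The expected number of such $\lambda$ with $M\lambda=\mathbf{e}$ is therefore at most
\[
2^{O(\sqrt r)}\prod_{\delta(p)=0}\frac{|U_{i(p)}|}{|W_{i(p)}|}\prod_{\delta(p)=1}\frac{|U_{i(p)}|}{|W'_{i(p)}|}\leq2^{-k/4+O(r^{2/3})}.
\]
Since $k\geq r/4$, summing over the data proves the lemma.
\end{proof}

\section{Equidistribution of Legendre symbols}\label{sEqui}
We need two known estimates. The first is due to Heath-Brown \cite[Lemma~4]{HB}.

\begin{prop}\label{pHB}
Let $\alpha_a,\beta_b$ be complex numbers of absolute value at most $1$. Then, uniformly in $Y$,
\[
\sum_{a,b}\alpha_a\beta_b\leg{b}{a}\ll Y_1Y_2\min(Y_1,Y_2)^{-1/32},
\]
where the sum is over odd squarefree $a\in(Y_1,2Y_1]$ and $b\in(Y_2,2Y_2]$ with $ab\leq Y$.
\end{prop}

The second is the prime number theorem for progressions combined with the theorem of Landau and Page, see \cite[Chapters~14 and~20]{Davenport}.

\begin{prop}\label{pPage}
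There are absolute constants $c,c'>0$ with the following property. For large $Q$, at most one primitive real character of conductor at most $Q$ has a real zero exceeding $1-c'/\log Q$. If $\chi$ is a non-principal character of modulus at most $Q$ that is not induced by this exceptional character, and $\log Y\geq(\log Q)^{5/2}$, then
\[
\sum_{p\leq Y}\chi(p)\ll Y\exp(-c\sqrt{\log Y}).
\]
\end{prop}

\begin{mydef}
The \emph{configuration} of a squarefree integer $d$ with odd prime divisors $p_1,\dots,p_r$ consists of the parity of $d$, the residues of the $p_j$ modulo $8$, and the symbols $\leg{p_i}{p_j}$ for $i<j$. In a \emph{random configuration} of size $r$, at most $r^{1/5}$ of the primes are declared small. The parity and all data involving only small primes are fixed arbitrarily, and the remaining data are independent and uniform.
\end{mydef}

By Dirichlet's theorem every configuration comes from some integer. Permutations of the primes act on configurations through quadratic reciprocity.

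\begin{theorem}\label{tEqui}
Let $\mathcal{B}$ be a set of configurations that is invariant under permutations of the primes. Suppose that a random configuration of size $r$ lies in $\mathcal{B}$ with probability at most $\eta+o(1)$ as $r\to\infty$, uniformly in the fixed data. Then at most $(\eta+o(1))N$ squarefree $d\leq N$ have their configuration in $\mathcal{B}$.
\end{theorem}

\begin{proof}
Put
\[
y=\log\log N,\qquad y_1=\exp(y^3),\qquad Q=\exp(y^4),\qquad y_2=\exp(y^{10}).
\]
The small primes will be those up to $y_2$. Let $d_0$ be the product of the prime divisors of $d$ up to $y_1$. Let $a$ be the number of prime divisors in $(y_1,y_2]$, and let $b$ be the number above $y_2$. By the Tur\'an--Kubilius inequality, we may discard $o(N)$ integers and assume that $d$ has between $y/2$ and $2y$ prime divisors, at most $20\log y$ of which are small. Then $8d_0\leq Q$. If there is an exceptional character for $Q$, its conductor $q_N$ tends to infinity with $N$, because $L(1,\chi)\neq0$ for each fixed $\chi$. So we may also discard the $O(N/q_N)$ integers with $q_N\mid8d_0$. All these conditions depend only on $(d_0,a,b)$.

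Fix a remaining triple $(d_0,a,b)$, and fix the part of the configuration that involves only small primes. Let $\mathcal{T}$ be the set of tuples $(p_1,\dots,p_{a+b})$ of distinct primes, compatible with this part, such that
\[
y_1<p_1,\dots,p_a\leq y_2<p_{a+1},\dots,p_{a+b},\qquad d_0p_1\cdots p_{a+b}\leq N.
\]
The rest of the configuration is an element of an $\FF_2$-vector space $\mathcal{V}$ of dimension $O(y^2)$. A character of $\mathcal{V}$ is a product of factors $\chi_j(p_j)$ with $j>a$, where $\chi_j$ is a real character modulo $8d_0$, and of some symbols $\leg{p_i}{p_j}$ with $i<j$ and $j>a$. We claim that the sum over $\mathcal{T}$ of a non-trivial character is
\begin{equation}\label{eChar}
\ll\frac{N}{d_0}\exp(-y^3/40).
\end{equation}

Suppose that a symbol $\leg{p_i}{p_j}$ occurs. Fix the other primes, with product $n$, and put $Y=N/(d_0n)$. Apart from this symbol and the inequality $p_ip_j\leq Y$, every factor and every condition involves at most one of $p_i,p_j$. Here we may drop the condition $p_i\neq p_j$, since the symbol vanishes when it fails. A dyadic decomposition and Proposition~\ref{pHB} bound the sum by $O(Y(\log N)^2y_1^{-1/32})$. If no such symbol occurs, then some $\chi_j$ is non-principal. Fix all primes except $p_j$, and define $n$ and $Y$ as before. The sum over $p_j$ is empty or has $Y>y_2$, so it is $O(Y\exp(-cy^5))$ by Proposition~\ref{pPage}. In both cases the sum of $1/n$ over the fixed primes is at most $(\sum_{p\leq N}1/p)^{2y}=\exp(O(y\log y))$. This proves \eqref{eChar}.

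So each element of $\mathcal{V}$ is attained by $|\mathcal{T}|/|\mathcal{V}|$ tuples, up to the error \eqref{eChar}. Each $d$ corresponds to $a!\,b!$ tuples, and $\mathcal{B}$ is invariant under permutations. We now sum over the $2^{O(y^2)}$ relevant configurations in $\mathcal{B}$, divide by $a!\,b!$, and sum over $(d_0,a,b)$. The main terms contribute at most $(\eta+o(1))N$. Since $\sum1/d_0\ll y^3$, the errors contribute $o(N)$.
\end{proof}

\section{Proof of main theorems}\label{sProof}
\begin{proof}[Proof of Theorem~\ref{Thm2}]
If the conjecture fails, Theorem~\ref{tCone} gives a splitting with a non-zero strict solution at the generic point of a curve. By specialization there is one at each of the infinitely many $\overline{\FF}_2$-points of that curve.
\end{proof}

For the remainder of the paper we fix $m$, $F_0$ and $z_0$ as in Proposition~\ref{pABC}. Implied constants are absolute, while the terms $o(1)$ may depend on $m$. We call a splitting \emph{bad} if it has one of the properties (A), (B), (C).

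\begin{prop}\label{pRandom}
A random configuration of size $r$ has a bad splitting with probability $O(2^{-m})+o(1)$.
\end{prop}

\begin{proof}[Proof that Proposition~\ref{pRandom} implies Theorem~\ref{Thm1}]
Whether $d$ has a bad splitting depends only on its configuration, and not on the order of the primes. By Theorem~\ref{tEqui}, the integers with a bad splitting have upper density $O(2^{-m})$. The integers with no prime divisor congruent to $\pm3$ modulo $8$ have density zero. By Proposition~\ref{pABC}, every counterexample lies in one of these two sets. Now let $m$ tend to infinity.
\end{proof}

We next reduce to a single splitting. A \emph{candidate} is a pair $(d_1,d_2)$ that satisfies the definition of a splitting, except possibly for the condition on Hilbert symbols. Once the residues modulo $8$ are fixed, we call a candidate \emph{balanced} if the size of each of its blocks is within $2r^{2/3}$ of $r/8$.

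\begin{prop}\label{pOne}
Fix the residues modulo $8$ in a random configuration of size $r$, and fix a balanced candidate. Conditionally on being a splitting, it is bad with probability $O(2^{-m})+o(1)$.
\end{prop}

\begin{proof}[Proof that Proposition~\ref{pOne} implies Proposition~\ref{pRandom}]
By Hoeffding's inequality we may fix the residues and assume that the number of primes in each odd class modulo $8$ is within $r^{2/3}$ of $r/4$. There are at most $2^{r+1}$ candidates. By Hoeffding's inequality again, $O(2^r\exp(-r^{1/3}))$ of them are not balanced.

A candidate with $P_1$ or $P_2$ empty is not a splitting, since each of $-1,2,-2$ is a non-residue modulo some prime in $P$. For any other candidate, being a splitting prescribes the row and column sums of the $P_1\times P_2$ array of Legendre symbols. If both sets contain a large prime, this has probability at most $2^{1-r}$. If only one of them does, the conditions at the large primes are independent, and the probability is at most $2^{r^{1/5}-r}$.

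So the expected number of unbalanced splittings is $o(1)$, and the expected number of balanced splittings is at most $4$. By Proposition~\ref{pOne}, the expected number of bad splittings is $O(2^{-m})+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pOne}]
We begin by describing the conditional distribution. Choose large primes $p_1\in P_1$ and $p_2\in P_2$. Put $I=P\setminus\{p_1,p_2\}$ and $n=|I|=r-2$. For $p\in I\cap P_i$ and $q\in I$ define
\[
i(p)=i,\qquad A(p,q)=(-d_i,q)_p.
\]
For $p\neq q$ this is the Legendre symbol of $q$ modulo $p$, written additively, and $A(p,p)$ is the Legendre symbol of $d_i/p$ modulo $p$. So giving $A$ amounts to giving the symbols within $I$ together with the symbol between each $p\in I$ and $p_{i(p)}$.

For any $A$, the condition $(d_1,d_2)_p=0$ determines the symbol between $p\in I$ and $p_{3-i(p)}$. The condition at $p_1$ then determines the symbol between $p_1$ and $p_2$. By reciprocity, the condition at $p_2$ is now equivalent to $(d_1,d_2)_2=0$, which depends only on the fixed residues. So conditioning on a splitting does not change the distribution of $A$. After we also fix its diagonal entries at the small primes, $A$ is a random matrix as in Section~\ref{sComb}.

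Every $x\in H\otimes F$ can be written uniquely as $x=\zeta+\sum_{p\in I}\lambda_p[p]$, where $\zeta\in Z\otimes F$ and $[p]$ is placed in $H_{i(p)}$. Then
\begin{equation}\label{eM}
E_p(x)=(M(\xi)\lambda)_p+E_p(\zeta)\quad\text{for }p\in I.
\end{equation}
Moreover $\loc(x)$ is a surjective linear function of $\zeta$ and the block sums $\mathbf{s}$ of $\lambda$. Over $F_0$, each value of $\loc(x)$ therefore comes from $|F_0|^{5+8-6}=|F_0|^7$ pairs $(\zeta,\mathbf{s})$.

\medskip
\emph{Property \textup{(C)}.} Fix $t_0$ and $(Y,e)$. By \eqref{eM} and Lemma~\ref{lMoment}, the expected number of solutions with $\lambda\neq0$ and $\loc(x)\in Y$ is at most $2|F_0|^{e-1}+o(1)$. By Lemma~\ref{lZ}(i), property (C) requires at least $|F_0|^e-|F_0|^2$ of them. Markov's inequality gives the bound $O(2^{-m})+o(1)$.

\medskip
\emph{Property \textup{(B)}.} At both points, a non-zero strict solution has $\lambda\neq0$ by Lemma~\ref{lZ}(ii). At $(z_0,0,1)$, the expected number of non-zero strict solutions is at most $1+o(1)$ by Lemma~\ref{lMoment}. At $(z_0,1,0)$ the two sides decouple, so it suffices to consider strict solutions $(x_1,0)$ and $(0,x_2)$. Each side has at most $|F_0|^4$ pairs $(\zeta,\mathbf{s})$ with $\loc(x)=0$, so the expected number of non-zero solutions of these shapes is at most $2+o(1)$. A non-zero solution has $|F_0|-1$ non-zero multiples, and Markov's inequality again gives $O(2^{-m})+o(1)$.

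\medskip
\emph{Property \textup{(A)}.} We first remove one equation to obtain a square system, and show that it has corank at most $1$ along every ordinary curve. We then restore the missing equation.

Choose $q_0\in I$ with $\theta(q_0)=1$. Order $I$ so that $q_0$ and the small primes come first, followed by the other primes taken from the blocks in turn. Then the set $I_k$ of the first $k$ primes is balanced for all $k\geq k_0:=\lceil r/4\rceil$. For such $k$, let $\MM_k(\xi)$ be the matrix of the linear map
\[
(\zeta,\lambda)\in(Z\otimes F)\oplus F^{I_k}\ \longmapsto\ \Big(\loc(x),\ \big(E_p(x)+\theta(p)E_{q_0}(x)\big)_{p\in I_k\setminus\{q_0\}}\Big).
\]
It is a square matrix of size $k+5$, and it depends only on the entries of $A$ indexed by $I_k$. We obtain $\MM_{k+1}$ from it by adding one row and one column. Every strict solution lies in the kernel of $\MM_n$.

Let $\mathcal{P}$ consist of the generic point $\xi_0$ of $\PP^2_{\FF_2}$ and the generic points of the ordinary curves, all normalized by $w=1$. Let $\xi\in\mathcal{P}$. A non-zero vector $(\zeta,\lambda)$ in the right kernel of $\MM_k(\xi)$ has $\lambda\neq0$ by Lemma~\ref{lZ}(ii), and $M\lambda$ is constant on the blocks of $I_k$ by \eqref{eZ} and \eqref{eM}. A non-zero vector in the left kernel is a relation between the coordinates of $\loc$ and a combination $\sum_{p\in I_k}\mu_pE_p$. Here $\mu\neq0$ because $\loc$ is surjective, and $M^{\mathsf{T}}\mu$ is constant on the blocks of $I_k$. We apply Lemma~\ref{lSpread} to every $I_k$. Outside an event of probability $o(1)$, all these vectors $\lambda$ and $\mu$ are \emph{spread}, by which we mean that their coordinates span an $\FF_2$-space of dimension greater than $r^{1/4}$.

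Write $\nu_k(\xi)$ for the corank of $\MM_k(\xi)$, and put
\[
g_k=\nu_k(\xi_0),\qquad c_k=\max_{\xi\in\mathcal{P}}\nu_k(\xi).
\]
We call $\xi\in\mathcal{P}$ \emph{special} at step $k$ if $\xi=\xi_0$ or $\nu_k(\xi)>g_k$. A non-zero minor of $\MM_k$ of maximal size is a form of degree less than $k$ that vanishes on every special curve. So there are at most $k$ special points.

Reveal the entries of $A$ indexed by $I_k$. Let $\xi$ be special with $\nu_k(\xi)>0$. Choose non-zero vectors in the right and left kernels, and suppose that they are spread. Let $U_1,U_2$ be the spans of the coordinates of $\lambda$ on the two sides. The value of the new row on the right kernel vector is uniform on a coset of $U_i+zU_{3-i}$, where $i$ is the side of the new prime. As $z\neq0$, this space has dimension at least $r^{1/4}/2$. The same reasoning applies to the new column and the left kernel vector. If both values are non-zero, then the rank increases by $2$, so that $\nu_{k+1}(\xi)=\nu_k(\xi)-1$. By a union bound, with probability $1-o(1)$ this happens for all $k_0\leq k<n$ and all special points of positive corank.

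In any case $\nu_{k+1}(\xi)\leq\nu_k(\xi)+1$. So with probability $1-o(1)$ we have, for all these $k$,
\begin{equation}\label{eStep}
g_{k+1}\leq\max(g_k-1,1),\qquad c_{k+1}\leq\max(c_k-1,g_k+1).
\end{equation}
The quantity $h_k=\max(c_k,g_k+2)$ satisfies $h_{k_0}\leq k_0+7$ and $h_{k+1}\leq\max(h_k-1,3)$. Hence $h_{n-2}\leq3$ for large $r$, and \eqref{eStep} gives $c_{n-1}\leq2$.

We next show that $g_{n-1}=g_n=0$ outside an event of probability $O(2^{-m})+o(1)$. Let $k\in\{n-1,n\}$. If $g_k>0$, then $\MM_k$ is singular at $(z_0,1,z_0)$. A non-zero kernel vector at this point has $\lambda\neq0$ by Lemma~\ref{lZ}(ii). There are $|F_0|^8$ possibilities for the triple $(\zeta,\mathbf{s},E_{q_0}(x))$, and each determines $M\lambda$. So Lemma~\ref{lMoment} bounds the expected number of non-zero kernel vectors by $1+o(1)$, and Markov's inequality proves the claim. A last application of \eqref{eStep} now gives $c_n\leq1$.

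We have shown that, outside an event of probability $O(2^{-m})+o(1)$, the matrix $A$ is \emph{good} in the following sense. The matrix $\MM_n$ is singular along at most $n$ ordinary curves, and at each of their generic points its kernel is spanned by a single vector $x$ whose part $\lambda$ is spread.

It remains to restore the equation $E_{q_0}(x)=0$. Let $v\in\FF_2^I$ be independent of $A$ and uniform among the vectors supported on the large primes. Put
\[
A'(p,q)=A(p,q)+\theta(p)v_q+v_p\theta(q).
\]
The added matrix is symmetric and vanishes on pairs of small primes, so $A'$ has the same distribution as $A$. If $\loc(x)=0$, then $\sum_q\theta(q)\lambda_q=0$, because $\theta$ kills $2$ and $d_2$. Recall also that $\theta$ is supported on side $2$. For such $x$, replacing $A$ by $A'$ in \eqref{eM} therefore adds $\theta(p)\,\ell_v(\lambda)$ to $E_p(x)$, where
\[
\ell_v(\lambda)=\sum_{i(q)=2}v_q\lambda_q+z\sum_{i(q)=1}v_q\lambda_q.
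\]
So the kernel of $\MM_n(\xi)$ is the same for $A$ and $A'$ at every $\xi\in\mathcal{P}$, while $E_{q_0}(x)$ changes by $\ell_v(\lambda)$. If $\lambda$ is spread, then $\ell_v(\lambda)$ is uniform on an $\FF_2$-space of dimension at least $r^{1/4}/2-r^{1/5}$. Given a good $A$, the probability that $A'$ has property (A) is thus at most
\[
n\cdot2^{r^{1/5}-r^{1/4}/2}=o(1).
\]
Hence property (A) has probability $O(2^{-m})+o(1)$, and the proof is complete.
\end{proof}

\end{document}
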